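\documentclass[11pt]{article}
\usepackage[total={7in, 8in}]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\B{\mathcal{B}}
\newcommand\W{\mathcal{W}}
\newcommand\eps{\epsilon}
\newcommand\ord{\operatorname{ord}}
\newcommand\tr{\operatorname{tr}}
\newcommand\diag{\operatorname{diag}}
\newcommand\supp{\operatorname{Supp}}
\renewcommand\Re{\operatorname{Re}}

\title{Stability of convolution powers and evolution systems\\ in the maximum norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
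A finitely supported matrix valued function on $\Z^d$ is stable if its convolution powers are bounded in $\ell^1$, that is, if the associated system of difference equations is stable in the maximum norm. The problem of characterizing stability goes back to V. Thom\'ee, S. I. Serdyukova and M. V. Fedoryuk. We solve it in every dimension and for matrices of every size, with no hypothesis on the Fourier transform. The same criterion characterizes the constant coefficient systems $\partial_tu+P(D)u=0$, of any order and type, which are well posed in the maximum norm. It consists of the resolvent condition of Kreiss and two algebraic conditions on the principal parts of the space-time resolvent. It follows that stability and well-posedness in the maximum norm are semialgebraic and decidable properties of the coefficients. When the Fourier transform has only finitely many eigenvalues on the unit circle, we also show that stability is equivalent to a local limit theorem in $\ell^1$.
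\end{abstract}

\section{Introduction}\label{sec:Intro}

Let $\mathrm{M}_N(\C)$ be the algebra of $N\times N$ complex matrices with the operator norm $|\cdot|$, and let $\phi:\Z^d\to\mathrm{M}_N(\C)$ be finitely supported. Its convolution powers and its Fourier transform are
\[
\phi^{(0)}=\delta_0I,\qquad \phi^{(n)}(x)=\sum_{y\in\Z^d}\phi^{(n-1)}(x-y)\phi(y),\qquad \hat\phi(\xi)=\sum_{x\in\Z^d}\phi(x)e^{ix\cdot\xi}.
\]
We call $\phi$ \textit{stable} if the norms $\|\phi^{(n)}\|_1=\sum_x|\phi^{(n)}(x)|$ are bounded. This says that the scheme $u_{n+1}=\phi*u_n$ is stable in the maximum norm. Explicit multistep schemes, linear lattice Boltzmann schemes and schemes with periodic coefficients can all be written in this form.\\

\noindent There is a parallel notion for the system $\partial_tu+P(D)u=0$ on $\R^d$, where $P$ is a polynomial with coefficients in $\mathrm{M}_N(\C)$ and $D=i\nabla$. We call $P$ \textit{stable} if the functions $e^{-tP(\xi)}$, $t>0$, are Fourier transforms of measures of uniformly bounded total variation. The Cauchy problem is \textit{well posed in the maximum norm} if this holds for $0<t\le1$ or, equivalently, if $P+\omega I$ is stable for some $\omega\in\R$. We refer to the two settings as the \textit{lattice case} and the \textit{continuum case}, and we consider three questions.
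\begin{enumerate}[(i)]
\item\label{q1} Which $\phi$, and which $P$, are stable?
\item\label{q2} Can stability be decided from the coefficients by a finite computation?
\item\label{q3} What do the convolution powers of a stable $\phi$ look like for large $n$?
\end{enumerate}

\noindent With the $L^2$ norm in place of the maximum norm, Question \eqref{q1} is answered in both cases by the Kreiss matrix theorem \cite{Kreiss59,Kreiss62}. For the maximum norm on $\Z$, Thom\'ee \cite{Thomee} settled the scalar case and Serdyukova \cite{Serdyukova} treated systems. In higher dimensions, Widlund \cite{Widlund} proved the stability of parabolic schemes, and Fedoryuk \cite{Fedoryuk} gave conditions for stability and for instability. Brenner \cite{Brenner} characterized the first order systems which are well posed in the maximum norm.

Following work of Diaconis and Saloff-Coste \cite{DSC} on $\Z$, Randles and Saloff-Coste \cite{RSC} proved stability and a local limit theorem for scalar $\phi$ on $\Z^d$ with $\sup|\hat\phi|=1$, assuming that every maximum point of $|\hat\phi|$ is of positive homogeneous type. The general stability problem is Question (iv) of their article. Under the same hypothesis, Alves, Randles and Valdovinos \cite{ARV} recently obtained generalized Gaussian bounds and expansions to every order. Bellotti \cite{Bellotti} obtained asymptotics for systems on $\Z$ whose unimodular eigenvalues are simple. For $d\ge2$ we know of no general characterization in the literature.\\

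\noindent The following example shows that the answer cannot be read from the eigenvalues, even when $\ell^2$ stability is granted. On $\Z^2$, put $s_j=\frac14\sin^2(\xi_j/2)$, $s=s_1+s_2$ and
\begin{equation}\label{eq:example}
\hat\phi(\xi)=\begin{pmatrix}1-s&b_1s_1+b_2s_2\\0&1-s^2\end{pmatrix},\qquad b_1,b_2\in\C.
\end{equation}
The matrices $\hat\phi(\xi)^n$ are uniformly bounded, and both diagonal entries are stable by \cite{RSC}. If $b_1=b_2$, the upper right entry of $\hat\phi^n$ is $b_1((1-s^2)^n-(1-s)^n)/(1-s)$, so $\phi$ is stable. We will see that $\phi$ is unstable whenever $b_1\ne b_2$.\\

\noindent Our criterion treats time and space on the same footing. Set $m=d+1$ and $\zeta=(\tau,\xi)\in\R^m$. For $\eps>0$, define
\[
T(\eps,\zeta)=(1+\eps)I-e^{i\tau}\hat\phi(\xi)\qquad\text{or}\qquad T(\eps,\zeta)=(\eps-i\tau)I+P(\xi)
\]
in the lattice and continuum cases respectively. The \textit{characteristic determinant} $p$ and the normalized \textit{resolvent} $K$ are
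\[
p=\det T,\qquad K=\eps T^{-1}=g/p,\qquad\text{where } g=\eps\operatorname{adj}T.
\]
For $t>0$ and a real vector $w$, we write $t^w$ for the diagonal matrix with entries $t^{w_j}$.

\begin{definition}\label{def:principal}
A frame is a pair $(\zeta_0,A)\in\R^m\times\mathrm{Gl}_m(\R)$. It defines coordinates $\eta$ by $\zeta=\zeta_0+A\eta$. A weight is a vector $w=(w_0,w')=(w_0,w_1,\dots,w_m)$ in $\W$, where $\W=[0,\infty)^{1+m}$ in the lattice case and $\W=\R^{1+m}$ in the continuum case. Let $u$ be an entire function, required to be a polynomial in the continuum case, and write $u(\eps,\zeta_0+A\eta)=\sum_\gamma c_\gamma(\eps,\eta)^\gamma$. The order and the principal part of $u$ are
\[
\ord_wu=\min\{w\cdot\gamma:c_\gamma\ne0\},\qquad u_w(\eps,\eta)=\sum_{w\cdot\gamma=\ord_wu}c_\gamma(\eps,\eta)^\gamma .
\]
If $K$ is bounded, its principal part is
\[
K_w(\eps,\eta)=\lim_{t\to0^+}K(t^{w_0}\eps,\zeta_0+At^{w'}\eta).
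\]
For each $\eps>0$ this limit exists for almost every $\eta$. It equals $g_w/p_w$ if $\ord_wg=\ord_wp$, and $0$ otherwise.
\end{definition}

\noindent Our main theorem answers Question \eqref{q1}.

\begin{theorem}\label{thm:Main}
A finitely supported $\phi:\Z^d\to\mathrm{M}_N(\C)$, or a matrix polynomial $P$ on $\R^d$, is stable if and only if the following conditions hold, the last two in every frame and for every integer weight $w$.
\begin{enumerate}
\item[\textup{(H1)}] $T$ is invertible and $K$ is bounded on $(0,\infty)\times\R^m$.
\item[\textup{(H2)}] If $w_1,\dots,w_m$ are distinct and non-zero, then $p_w(\eps,\eta)\ne0$ for all $\eps>0$ and $\eta\in(\R\setminus\{0\})^m$.
\item[\textup{(H3)}] If $a\in\R^m$ and $K_w(\eps,t^a\eta)=K_w(\eps,\eta)$ for all $t>0$, then $K_w$ is independent of every $\eta_j$ with $a_j\ne0$.
\end{enumerate}
\end{theorem}

\noindent Condition (H1) is the resolvent condition of Kreiss. Condition (H2) excludes dispersion: it fails for the principal parts $\tau-\xi^2$ and $\tau-\xi^3$ of the Schr\"odinger equation and the Lax--Wendroff scheme. Condition (H3) excludes singular integrals. For the example \eqref{eq:example}, the standard frame and the weight $w=(3,3,1,1)$ give
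\[
K_w=\frac{\eps}{\eps-i\tau}\begin{pmatrix}0&(b_1\xi_1^2+b_2\xi_2^2)/|\xi|^2\\0&1\end{pmatrix}.
\]
This is invariant under dilations of $\xi$, so (H3) fails unless $b_1=b_2$.\\

\noindent Although there are infinitely many frames and weights, only finitely many Newton polyhedra occur. This leads to an answer to Question \eqref{q2}.

\begin{theorem}\label{thm:Decide}
Fix $d$, $N$, a finite set $S\subseteq\Z^d$ and an integer $k$. Consider the set of stable $\phi$ supported in $S$, the set of stable $P$ of degree at most $k$, and the set of $P$ of degree at most $k$ which are well posed in the maximum norm. Each is defined by a finite Boolean combination of polynomial inequalities, with integer coefficients, in the real and imaginary parts of the coefficients of $\phi$ or $P$. There is an algorithm which produces these inequalities. In particular, all three properties are decidable for systems with algebraic coefficients.
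\end{theorem}

\noindent The algorithm uses quantifier elimination, and we make no claim about its efficiency. In Section \ref{sec:Examples} we check the criterion by hand for several classes of systems. To address Question \eqref{q3}, put
\[
\Omega(\phi)=\{(\lambda,\xi)\in\C\times(-\pi,\pi]^d:\ |\lambda|=1,\ \lambda\text{ is an eigenvalue of }\hat\phi(\xi)\}.
\]

\begin{theorem}\label{thm:LLT}
Let $\phi:\Z^d\to\mathrm{M}_N(\C)$ be finitely supported with $\Omega(\phi)$ finite. Then $\phi$ is stable if and only if there are finitely many $(\lambda_q,\xi_q)\in\Omega(\phi)$ (not necessarily distinct), drifts $\alpha_q\in\R^d$, diagonalizable real matrices $E_q$ with spectrum in $\mathbb{Q}\cap(0,1]$ and attractors $H_q\in L^1(\R^d;\mathrm{M}_N(\C))$ such that
\[
\lim_{n\to\infty}\int_{\R^d}\Big|\phi^{(n)}(\lfloor x\rfloor)-\sum_q\lambda_q^ne^{-i\lfloor x\rfloor\cdot\xi_q}\,n^{-\tr E_q}H_q\big(n^{-E_q}(x-n\alpha_q)\big)\Big|\,dx=0.
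\]
\end{theorem}

\noindent The proofs do not separate eigenvalues, and they do not pass through Gaussian bounds, which can fail for stable systems (Subsection \ref{subsec:drifts}). Several ingredients have a history. Cohen's idempotent theorem \cite{Cohen} was applied to bounded convolution powers by Schreiber \cite{Schreiber}; here it is applied to the order of vanishing of $p$ along arcs. The obstruction behind (H3) appears in the work of de Leeuw and Mirkil \cite{dLM} and of Boman \cite{Boman} on sup-norm inequalities. Lower bounds from non-degenerate principal parts belong to the Newton polyhedron method \cite{GV}, and our size estimate resembles those for the flag kernels of Nagel, Ricci and Stein \cite{NRS}. That size estimate alone loses powers of a logarithm. The main point is that (H3) removes the loss, by concentrating the kernel near finitely many scales.\\

\noindent Section \ref{sec:Principal} collects the properties of principal parts. Section \ref{sec:Resolvent} proves that the three conditions are necessary. Section \ref{sec:Pointwise} contains the pointwise kernel estimate, from which Theorems \ref{thm:Main} and \ref{thm:Decide} are deduced in Section \ref{sec:Stability} and Theorem \ref{thm:LLT} in Section \ref{sec:LLT}. Section \ref{sec:Examples} gives examples, and the Appendix contains two geometric lemmas.\\

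\noindent\textbf{Notation:} The standard basis of $\R^m$ is $e_1,\dots,e_m$, the floor $\lfloor x\rfloor$ is taken coordinatewise, and $(\sigma\partial)^\beta=\prod_j(\sigma_j\partial_{\sigma_j})^{\beta_j}$. The positive constants $C,c,\kappa$ may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. We write $\B$ for the Banach algebra of Fourier transforms of finite (matrix valued) measures on a Euclidean space, normed by total variation. Its elements are uniformly continuous, and composition with an affine map does not increase the norm. By weak-$*$ compactness, an almost everywhere limit of functions of norm at most $C$ agrees almost everywhere with a function of norm at most $C$.

\section{Principal parts and weights}\label{sec:Principal}

In this section we assume (H1), fix a frame, and regard all functions as functions of $(\eps,\eta)$. We have $T(\eps,\zeta)=\eps I+T(0,\zeta)$. Since $\tau$ is arbitrary in (H1), the eigenvalues of $T(0,\zeta)$ have non-negative real part. Therefore
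\begin{equation}\label{eq:double}
|p(\eps,\eta)|\le|p(s\eps,\eta)|\le s^N|p(\eps,\eta)|\qquad(s\ge1).
\end{equation}
For $u\ne0$ as in Definition \ref{def:principal}, dominated convergence in the Taylor series shows that $t^{-\ord_wu}u(t^wz)\to u_w(z)$ locally uniformly as $t\to0$. Thus $p_w$ also satisfies \eqref{eq:double}, and the real zero set of $p_w(\eps,\cdot)$ is a null set which does not depend on $\eps>0$. The boundedness of $K$ forces $\ord_wg\ge\ord_wp$. This justifies the assertions about $K_w$ in Definition \ref{def:principal}.

There is a finite set $V(u)$ of exponents of $u$ such that $\ord_wu=\min_{\gamma\in V(u)}w\cdot\gamma$ for all $w\in\W$. In the continuum case we take all the exponents. In the lattice case we take those which are minimal for the coordinatewise order; there are finitely many by Dickson's lemma.

\begin{lemma}\label{lem:normal}
Let $u\neq0$. The functions $u^w(z)=e^{\ord_wu}u(e^{-w}z)$, $w\in\W$, are bounded on compact subsets of $\C^{1+m}$, uniformly in $w$. If $u$ is scalar and $Q\subseteq\R^{1+m}$ is compact, there are $C,\kappa>0$ such that $|\{z\in Q:|u^w(z)|<\lambda\}|\le C\lambda^\kappa$ for all $w\in\W$ and $\lambda>0$.
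\end{lemma}
\begin{proof}
The Taylor coefficients of $u^w$ are dominated by those of $u$, and at least one coefficient indexed by $V(u)$ is unchanged. So the closure of the family is a compact set of entire functions which does not contain $0$. For each function in this closure and each point of $Q$, some directional derivative (of order $\geq0$) of the real or imaginary part is non-zero. It stays bounded away from zero for nearby functions and points. The van der Corput sublevel estimate \cite{CCW}, applied along lines, and compactness give the result.
\end{proof}

\noindent To measure the dependence of $K$ on $\eta_j$, let $\tilde\eta$ be $\eta$ with its $j$th coordinate replaced by a new variable, also of weight $w_j$. Put
\[
q_j=g(\eps,\eta)p(\eps,\tilde\eta)-g(\eps,\tilde\eta)p(\eps,\eta),\qquad \delta_j(w)=\ord_wq_j-2\ord_wp .
\]
Then $\delta_j$ is continuous and piecewise linear with integer coefficients, unless $q_j=0$, in which case $\delta_j=\infty$. We have
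\begin{equation}\label{eq:difference}
K(\eps,\eta)-K(\eps,\tilde\eta)=\frac{q_j}{p(\eps,\eta)p(\eps,\tilde\eta)}.
\end{equation}
Rescaling this identity shows that $\delta_j(w)\ge0$, with equality if and only if $K_w$ depends on $\eta_j$.

\begin{lemma}\label{lem:oscillation}
For each $C_1\ge1$ there are $C,\kappa>0$ with the following property. If $w\in\W$, $\eps=e^{-w_0}$, $Q=\{\eta:|\eta_i|\le C_1e^{-w_i}\text{ for all }i\}$ and $|b|\le C_1e^{-w_j}$, then
\[
\int_Q|K(\eps,\eta)-K(\eps,\eta+be_j)|\,d\eta\le C|Q|e^{-\kappa\delta_j(w)}.
\]
\end{lemma}
\begin{proof}
We may assume $q_j\ne0$. Apply Lemma \ref{lem:normal} to $p$ on $[1,2]\times[-2C_1,2C_1]^m$ and use \eqref{eq:double}. This shows that $|p(\eps,\cdot)|\ge\lambda e^{-\ord_wp}$ at both $\eta$ and $\eta+be_j$, except for $\eta$ in a subset of $Q$ of measure at most $C\lambda^\kappa|Q|$. The same lemma, with one more variable, gives $|q_j|\le Ce^{-\ord_wq_j}$ at the points in question. By \eqref{eq:difference} and (H1), the integral is at most $C|Q|(\lambda^\kappa+\lambda^{-2}e^{-\delta_j(w)})$. Take $\lambda=e^{-\delta_j(w)/3}$.
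\end{proof}

\noindent We shall truncate frequencies at size $e^r$, where $r=0$ in the lattice case and $r\ge0$ in the continuum case. Let $\mathcal C$ be the cone of all $(w,r)$ with $r$ as above, $w\in\W$ and $w_j+r\ge0$ for $1\le j\le m$. On $\mathcal C$ define the continuous, piecewise linear function
\begin{equation}\label{eq:Lambda}
\Lambda(w,r)=\max_{1\le j\le m}\min\{w_j+r,\ \delta_j(w)\}\ge0,
\end{equation}
and consider the condition
\begin{enumerate}
\item[(H3$'$)] For each fixed $(w_0,r)$, there are only finitely many $w'$ with $\Lambda(w_0,w',r)=0$.
\end{enumerate}

\begin{lemma}\label{lem:finite}
Condition \textup{(H3)} implies \textup{(H3$'$)}. If \textup{(H3$'$)} holds, there are $c>0$ and finitely many linear maps $L:\R^2\to\R^m$ such that
\begin{equation}\label{eq:coercive}
\Lambda(w,r)\ge c\min_L|w'-L(w_0,r)|\qquad\text{on }\mathcal C.
\end{equation}
\end{lemma}
\begin{proof}
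Subdivide $\mathcal C$ into a finite fan of rational polyhedral cones on each of which $\Lambda$, $\ord_wp$ and $\ord_wg$ are linear. The zero set $Z$ of $\Lambda$ is a union of cones of the fan. Condition (H3$'$) says that $(w,r)\mapsto(w_0,r)$ is injective on each of these cones.

Suppose this fails. Then one of these cones contains an integer point $(w,r)$ and, for some $a\ne0$, all points $(w+s(0,a),r)$ with $|s|$ small. Choose $j$ with $a_j\ne0$. Then $w_j+r>0$, so $\delta_j=0$ along the segment for small $|s|$. Hence $K_w$ depends on $\eta_j$. Moreover the principal parts of $K$ along the segment are non-zero, so $g$ and $p$ have the same order there, say $\ord_wp+sb$. An exponent $(\gamma_0,\gamma')$ of $p_w$ or $g_w$ satisfies $s\,a\cdot\gamma'\ge sb$ for both signs of $s$, whence $a\cdot\gamma'=b$. Thus $K_w=g_w/p_w$ is invariant under $t^a$, which contradicts (H3).

Now assume (H3$'$). Each cone of $Z$ lies in the graph $w'=L(w_0,r)$ of a linear map. Write a point of $\mathcal C$ as $\sum t_iu_i$, where $t_i\ge0$ and the $u_i$ generate a cone of the fan. Deleting the terms with $\Lambda(u_i)>0$ gives a point of $Z$. Hence $\Lambda\ge c\operatorname{dist}(\cdot,Z)$, and \eqref{eq:coercive} follows.
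\end{proof}

\begin{remark}\label{rmk:essential}
In the lattice case, call $v\in[0,\infty)^m$ \textit{essential} if $K_{(1,v)}$ depends on every $\eta_j$ with $v_j>0$. Differentiating $K=\eps T^{-1}$ gives $|\nabla_\zeta K|\le C/\eps$, so $K_w$ is independent of $\eta_j$ when $w_j>w_0$. Thus essential vectors lie in $[0,1]^m$, and (H3$'$) says exactly that there are finitely many of them. They are then rational, and the maps in \eqref{eq:coercive} can be taken to be $L(w_0,r)=w_0v$ with $v$ essential.
\end{remark}

\section{Properties of the resolvent}\label{sec:Resolvent}

We first replace boundedness in time by boundedness on average, using a standard consequence of the semigroup law.

\begin{lemma}\label{lem:Abel}
Stability holds if and only if \textup{(H1)} holds and $\sup_{\eps>0}\|K(\eps,\cdot)\|_\B<\infty$. In the lattice case it suffices to take the supremum over $0<\eps\le1$.
\end{lemma}
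\begin{proof}
Under either condition we have, in the two cases,
\begin{equation}\label{eq:Abel}
K(\eps,\zeta)=\sum_{n\ge0}\frac{\eps}{(1+\eps)^{n+1}}e^{in\tau}\hat\phi(\xi)^n,\qquad K(\eps,\zeta)=\int_0^\infty\eps e^{-\eps t}e^{it\tau}e^{-tP(\xi)}\,dt .
\end{equation}
So stability gives a uniform bound in $\B$, and with it (H1).

Conversely, in the lattice case $\|K(\eps,\cdot)\|_\B=\sum_n\eps(1+\eps)^{-n-1}\|\phi^{(n)}\|_1$. Taking $\eps=1/n$ gives $\sum_{k\le n}\|\phi^{(k)}\|_1\le Cn$. It remains to average the inequality $2\|\phi^{(n)}\|_1^{1/2}\le\|\phi^{(k)}\|_1+\|\phi^{(n-k)}\|_1$ over $0\le k\le n$.

In the continuum case, take $\psi\in C_c^\infty(\R^d)$ with $\psi(0)=1$ and put $a_\rho(t)=\|\psi(\cdot/\rho)e^{-tP}\|_\B$. For fixed $\rho$ this grows at most polynomially in $t$, since the eigenvalues of $P$ have non-negative real part. By \eqref{eq:Abel},
\[
\int_0^\infty\eps e^{-\eps t}a_\rho(t)\,dt=\|\psi(\xi/\rho)K(\eps,\cdot)\|_\B\le C .
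\]
Since $\|\psi(\cdot/\rho)^2e^{-tP}\|_\B\le a_\rho(s)a_\rho(t-s)$, the same averaging bounds the left hand side uniformly in $t$ and $\rho$. Let $\rho\to\infty$.
\end{proof}

\noindent We use Cohen's idempotent theorem \cite{Cohen} in the following form. Let $G$ be a discrete abelian group and $Y\subseteq G$. If $1_Y$ is the Fourier transform of a finite measure on the dual group, then $Y$ is a finite Boolean combination of cosets of subgroups of $G$.

\begin{proposition}\label{prop:necessary}
Assume stability, and fix a frame, an integer weight $w$ and $\eps>0$.
\begin{enumerate}[a)]
\item If $w_1,\dots,w_m$ are non-zero, then $Y=\{\eta\in\R^m:p_w(\eps,\eta)=0\}$ is a finite union of proper affine subspaces.
\item $K_w(\eps,\cdot)$ agrees almost everywhere with a uniformly continuous function.
\end{enumerate}
Consequently \textup{(H2)} and \textup{(H3)} hold.
\end{proposition}
\begin{proof}
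Since $\eps\partial_\eps\log|p|=\Re\tr K$, Lemma \ref{lem:Abel} gives
\[
\big\|\log|p(\eps_1,\cdot)|-\log|p(\eps_2,\cdot)|\big\|_\B\le C|\log(\eps_1/\eps_2)| .
\]
Put $\zeta_t=\zeta_0+At^{w'}\eta$, and choose an integer $M>0$ so large that $t^{MN}p(t^{-M},\zeta_t)\to1$ as $t\to0$, for every $\eta$. The functions
\[
f_t(\eta)=\frac{\log|p(t^{w_0}\eps,\zeta_t)|-\log|p(t^{-M},\zeta_t)|}{\log t}-MN-\ord_wp,\qquad 0<t<1/2,
\]
are bounded in $\B$. For each $\eta$, the function $t\mapsto t^{-\ord_wp}p(t^{w_0}\eps,\zeta_t)$ is holomorphic at $0$, is not identically zero, and takes the value $p_w(\eps,\eta)$ there. So $f_t(\eta)$ converges to its order of vanishing $f(\eta)$. This is a non-negative integer, positive exactly on $Y$.

Now give $\R^m$ the discrete topology and regard the measures corresponding to the $f_t$ as measures on the dual group, the Bohr compactification. By weak-$*$ compactness, $f$ is the Fourier transform of a finite measure on that group. As $f$ takes finitely many values, $1_Y$ is a polynomial in $f$, and Cohen's theorem applies to $Y$. Our assumption on $w$ ensures that $p_w(\eps,\cdot)$ is a polynomial, so a) follows from Lemma \ref{lem:coset}.

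The set $Y$ does not depend on $\eps$, and is therefore invariant under $t^{w'}$. Suppose that $0,w_1,\dots,w_m$ are distinct and that $\eta$ has no zero coordinate. Then the curve $t\mapsto t^{w'}\eta$ meets each affine hyperplane in a finite set, so it cannot lie in $Y$. This proves (H2).

The function $K_w(\eps,\cdot)$ is an almost everywhere limit of a bounded family in $\B$, which gives b). Let $k$ be its uniformly continuous version. If $k$ is invariant under $t^a$ and $a_j\ne0$, then
\[
k(\eta+be_j)-k(\eta)=k(t^a\eta+t^{a_j}be_j)-k(t^a\eta).
\]
The right hand side tends to $0$ as $t^{a_j}\to0$. This proves (H3).
\end{proof}

\section{Pointwise bounds}\label{sec:Pointwise}

Throughout this section we assume (H1) and (H2) and fix $\chi\in C_c^\infty(\R^m)$. We estimate
\begin{equation}\label{eq:F}
F(X)=\int_{\R^m}\chi(\zeta/\rho)K(\eps,\zeta)e^{-iX\cdot\zeta}\,d\zeta,\qquad X\in\R^m.
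\end{equation}
In the lattice case $0<\eps\le1$ and $\rho=1$. In the continuum case $\eps>0$ and $\rho\ge1$. All constants are independent of $\eps$ and $\rho$.

\subsection{Decomposition of the resolvent}

\begin{lemma}\label{lem:symbol}
There are finitely many frames $(\zeta_\nu,A_\nu)$ and functions $\psi_\nu$, with $\sum_\nu\psi_\nu=1$ almost everywhere, such that the following holds. In the coordinates $\sigma$ of the $\nu$th frame, $u_\nu=\chi(\cdot/\rho)\psi_\nu K(\eps,\cdot)$ is smooth off the coordinate hyperplanes and $|(\sigma\partial)^\beta u_\nu|\le C_\beta$ for all $\beta$.
\end{lemma}
\begin{proof}
Fix a frame with coordinates $\sigma$. For $0\le k\le m$ and $0<c<1$, let $S_k(c)$ be the set of $\sigma\in(\R\setminus\{0\})^m$ such that each term of the list
\[
|\sigma_1|,\dots,|\sigma_k|,\ 1,\ |\sigma_{k+1}|,\dots,|\sigma_m|
\]
is at most $c$ times the preceding one. In the lattice case, $S_k(c)$ misses $\supp\chi$ if $k\ge1$ and $c$ is small, so there we consider only $k=0$. We claim that, for some $c$,
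\begin{equation}\label{eq:lower}
|p(\eps,\sigma)|^2\ge c\sum_{\gamma\in V(p)}(\eps,\sigma)^{2\gamma}\qquad\text{for all }\sigma\in S_k(c).
\end{equation}
The triples $(c,\eps,\sigma)$ which violate this form a bounded semianalytic set in the lattice case, and a semialgebraic set in the continuum case. Suppose that $c$ takes arbitrarily small values on this set. By the curve selection lemma \cite{Loj,BCR}, the set contains an arc, defined for small $t>0$ by convergent Laurent series, along which $c\to0$. Thus $(\eps,\sigma)=t^w(b+o(1))$ for an integer weight $w$, where $b_0>0$ and all $b_j\ne0$. The definition of $S_k(c)$ forces $0,w_1,\dots,w_m$ to be distinct. Along the arc, $p=t^{\ord_wp}(p_w(b)+o(1))$, while the sum in \eqref{eq:lower} is comparable to $t^{2\ord_wp}$. So $p_w(b)=0$, contrary to (H2). This proves the claim.

Given $\sigma\in S_k(c)$, define $w\in\W$ by $\eps=e^{-w_0}$ and $|\sigma_j|=e^{-w_j}$. By Lemma \ref{lem:normal}, Cauchy's estimates and $\ord_wg\ge\ord_wp$, all the derivatives $(\sigma\partial)^\beta p$ and $(\sigma\partial)^\beta g$ are $O(e^{-\ord_wp})$ at this point. By \eqref{eq:lower}, $|(\sigma\partial)^\beta K|\le C_\beta$ on $S_k(c)$. The functions $(\sigma\partial)^\beta\chi(\cdot/\rho)$ are bounded as well, since $|\sigma|\le C\rho$ on their support.

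Finally, apply Lemma \ref{lem:cover} to $\R\times\R^m$, with $\ell$ the first coordinate. A basis which has $\ell$ among its coordinates amounts to a frame and an index $k$, and we assign to it the constant $c$ found above. Off the coordinate hyperplanes, its cone meets $\{\ell=1\}$ in $S_k(c)$. The restriction of the partition of unity to $\{\ell=1\}$ has the required properties.
\end{proof}

\subsection{The kernel estimate}

We now decompose the space of the variable $X$. Let $\mathcal V$ be the finite set consisting of $e_1$ and the columns of the matrices $A_\nu$. For $A\in\mathrm{Gl}_m(\R)$, write $y=A^*X$, so that $X\cdot v=\sum_ja_jy_j$ when $v=Aa$. Choose $c(A)>0$ so small that, for each $v\in\mathcal V$, the first term with $a_j\ne0$ is in absolute value at least twice the sum of the absolute values of the others, everywhere on the cone
\[
\Sigma(A)=\{X:|y_{j+1}|\le c(A)|y_j|\text{ for }1\le j<m\}.
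\]
In particular,
\begin{equation}\label{eq:nocancel}
|X\cdot v|\ge\tfrac12\max_j|a_jy_j|\qquad(X\in\Sigma(A),\ v=Aa\in\mathcal V).
\end{equation}
By Lemma \ref{lem:cover}, finitely many of these cones cover $\R^m$. We fix one of them. For $X\in\Sigma(A)$, put
\begin{equation}\label{eq:h}
h_j=\frac1{\rho^{-1}+|y_j|}=e^{-w_j},\qquad \eps=e^{-w_0},\qquad\rho=e^r,\qquad[h]=h_1\cdots h_m .
\end{equation}
Then $(w,r)\in\mathcal C$. Let $\Lambda_\nu$ be the function \eqref{eq:Lambda} for the frame $(\zeta_\nu,A)$.

\begin{proposition}\label{prop:kernel}
There are $C,\kappa>0$ such that
\[
|F(X)|\le C[h]\sum_\nu e^{-\kappa\Lambda_\nu(w,r)}\qquad\text{for all }X\in\Sigma(A).
\]
\end{proposition}
\begin{proof}
Define a norm on $\R^m$ by $\|A\eta\|_h=\max_j|\eta_j|/h_j$. Let $\theta$ be a smooth function which equals $1$ on $[-1,1]^m$ and is supported in $[-2,2]^m$. For a parameter $R\ge1$, put
\[
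\theta_\nu(\zeta_\nu+A\eta)=\theta\Big(\frac{\eta_1}{Rh_1},\dots,\frac{\eta_m}{Rh_m}\Big),\qquad\Xi=\prod_\nu(1-\theta_\nu).
\]

\noindent\textit{Step 1.} We show that the region away from the points $\zeta_\nu$ contributes little:
\begin{equation}\label{eq:tail}
\Big|\int\chi(\zeta/\rho)\,\Xi(\zeta)K(\eps,\zeta)e^{-iX\cdot\zeta}\,d\zeta\Big|\le CR^{-1}[h].
\end{equation}
It suffices to treat the amplitude $\Xi u_\nu$. Write $\zeta=\zeta_\nu+\sum_k\sigma_kv_k$, where the $v_k$ are the columns of $A_\nu$. Set $X_k=X\cdot v_k$ and $\omega=(1+\sum_kX_k^2\sigma_k^2)^{1/2}$. On the support of $u_\nu$ we have $|\sigma|\le C\rho$, and so \eqref{eq:nocancel} gives
\begin{equation}\label{eq:width}
\|\sigma_kv_k\|_h\le C+2|X_k\sigma_k|\le C\omega,\qquad\|\zeta-\zeta_\nu\|_h\le C\omega .
\end{equation}
In particular $\omega\ge cR$ on the support of $\Xi u_\nu$.

The operator $\mathcal L=\omega^{-2}(1+i\sum_kX_k\sigma_k^2\partial_{\sigma_k})$ fixes $e^{-iX\cdot\zeta}$. Its transpose is
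\[
\mathcal L^tu=\omega^{-2}u-i\sum_k(1+\sigma_k\partial_{\sigma_k})(X_k\sigma_k\omega^{-2}u).
\]
The coefficients $\omega^{-2}$ and $X_k\sigma_k\omega^{-2}$ are $O(\omega^{-1})$, and so are all their derivatives $(\sigma\partial)^\beta$. We integrate by parts $m+1$ times in each orthant. There are no boundary terms, because of the factors $\sigma_k^2$.

Outside the supports of all the $\theta_\mu$, Lemma \ref{lem:symbol} and \eqref{eq:width} give
\[
|(\mathcal L^t)^{m+1}(\Xi u_\nu)|\le C\omega^{-m-1}\le C\|\zeta-\zeta_\nu\|_h^{-m-1}
\]
on the support of $u_\nu$. The integral of the last function over $\|\zeta-\zeta_\nu\|_h\ge R$ is $CR^{-1}[h]$. The supports of the $\theta_\mu$ have total volume at most $CR^m[h]$. On them, \eqref{eq:width} gives $|(\sigma\partial)^\beta\Xi|\le C(1+\omega/R)^{|\beta|}$, so the integrand is at most $C\omega^{-m-1}(1+\omega/R)^{m+1}\le CR^{-m-1}$. This proves \eqref{eq:tail}.\\

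\noindent\textit{Step 2.} Let $\Lambda_*=\min_\nu\Lambda_\nu(w,r)$. The part of $F(X)$ not covered by \eqref{eq:tail} is trivially $O(R^m[h])$. Taking $R=1$ proves the proposition when $\Lambda_*\le\log2$. So assume $\Lambda_*>\log 2$ and $1\le R\le e^{\Lambda_*}$. We have
\[
\chi(\cdot/\rho)(1-\Xi)=\sum_\nu\Theta_\nu,\qquad\Theta_\nu=\chi(\cdot/\rho)\,\theta_\nu\prod_{\mu<\nu}(1-\theta_\mu).
\]
Fix $\nu$, use the coordinates $\eta$ of the frame $(\zeta_\nu,A)$, and put $J(\Theta)=\int\Theta Ke^{-iy\cdot\eta}\,d\eta$. By \eqref{eq:Lambda} there is $j$ with $w_j+r\ge\Lambda_*$ and $\delta_j(w)\ge\Lambda_*$. The first inequality gives $Rh_j\le\rho$ and $|y_j|\ge1/(2h_j)$. Let $Uf(\eta)=f(\eta+(\pi/y_j)e_j)$. This translation changes the sign of $e^{-iy\cdot\eta}$, so
\begin{equation}\label{eq:shift}
2J(\Theta)=J((1-U)\Theta)+\int(U\Theta)(K-UK)e^{-iy\cdot\eta}\,d\eta .
\end{equation}
We apply \eqref{eq:shift} $m+1$ times, starting from $\Theta_\nu$. Define $\tilde w\in\W$ by $\tilde w_0=w_0$ and $e^{-\tilde w_i}=\min(Rh_i,\rho)$ for $i\geq1$. Then $|\tilde w_i-w_i|\le\log R$. All the amplitudes which occur are bounded and are supported in a box $Q=\{|\eta_i|\le C_1e^{-\tilde w_i}\}$ with $C_1$ fixed, and $|Q|\le CR^m[h]$. Since $Rh_j\le\rho$,
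\[
|(1-U)^{m+1}\Theta_\nu|\le Ch_j^{m+1}\|\partial_{\eta_j}^{m+1}\Theta_\nu\|_\infty\le CR^{-m-1}.
\]
We bound the integrals containing $K-UK$ by Lemma \ref{lem:oscillation}. As $\delta_j$ is Lipschitz or identically infinite, $\delta_j(\tilde w)\ge\Lambda_*-C\log R$. Therefore
\[
|J(\Theta_\nu)|\le C|Q|\big(R^{-m-1}+e^{-\kappa\delta_j(\tilde w)}\big)\le C[h]\big(R^{-1}+R^Ce^{-\kappa\Lambda_*}\big).
\]
Take $R=e^{\kappa'\Lambda_*}$ with $\kappa'>0$ small. Together with \eqref{eq:tail}, this gives $|F(X)|\le C[h]e^{-\kappa'\Lambda_*}$.
\end{proof}

\section{Stability theory}\label{sec:Stability}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Necessity follows from Lemma \ref{lem:Abel} and Proposition \ref{prop:necessary}. By Lemma \ref{lem:finite}, it remains to deduce stability from (H1), (H2) and the validity of (H3$'$) in every frame.

On each orthant of the variable $y$, \eqref{eq:h} gives $[h]\,dy=dw'$. By Proposition \ref{prop:kernel} and \eqref{eq:coercive},
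\[
\int_{\Sigma(A)}|F(X)|\,dX\le C\sum_\nu\sum_L\int_{\R^m}e^{-c|w'-L(w_0,r)|}\,dw'\le C .
\]
Summing over the finitely many cones, we find that $\|F\|_{L^1}$ is bounded uniformly in $\eps$ and $\rho$.

In the continuum case, take $\chi(0)=1$ and let $\rho\to\infty$ to obtain $\|K(\eps,\cdot)\|_\B\le C$. In the lattice case, choose $\chi$ so that its translates by $2\pi\Z^m$ sum to $1$. The Fourier coefficients of $K(\eps,\cdot)$ are then $(2\pi)^{-m}F(X)$, $X\in\Z^m$. Since $\chi$ has compact support, $F=F*f$ for a fixed Schwartz function $f$, and hence $\sum_{X\in\Z^m}|F(X)|\le C\|F\|_{L^1}$. In both cases Lemma \ref{lem:Abel} gives stability.
\end{proof}

\noindent The proof shows that (H3) may be replaced by (H3$'$) in Theorem \ref{thm:Main}.

\begin{proof}[Proof of Theorem \ref{thm:Decide}]
By Tarski's theorem \cite{Tarski}, quantifiers can be eliminated effectively from first order formulas over the ordered field $\R$. So it suffices to express (H1), (H2) and (H3$'$) by such formulas. In the lattice case we describe a point $\zeta$ by $(e^{i\zeta_1},\dots,e^{i\zeta_m})$. Then (H1) is first order as it stands. Moreover, every Taylor coefficient of $p$ and of the $q_j$ in the frame $(\zeta_0,A)$ is a computable polynomial in the parameters, namely the coefficients of the system, the point $\zeta_0$ and the entries of $A$.

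Only a computable finite list of these Taylor coefficients matters. This is clear in the continuum case. In the lattice case, $p$ and $q_j$ are polynomials in $\eps$ of degree at most $2N$. Their coefficients are linear combinations of at most $M$ exponentials in the other variables, where $M$ is computable from $N$ and $S$. Thus $\gamma!\,c_\gamma$, as a function of one index $\gamma_i$ with $i\ge1$, satisfies a monic linear recurrence of order $M$. If $c_\gamma\ne0$ and $\gamma_i\ge M$, we can therefore lower $\gamma_i$ below $M$ and keep a non-zero coefficient. It follows that the exponents with $\gamma_i<M$ for all $i\ge1$ determine $\ord_wp$ and $\ord_wq_j$ on $\W$. They also include all the exponents of $p_w$ when $w_1,\dots,w_m>0$.

Now distinguish cases according to which coefficients in the list vanish. In each case $\Lambda$ is an explicit piecewise linear function, so (H3$'$) is either true or false, and we can decide which. Linear programming also lists the sets of exponents selected by the weights allowed in (H2). For each such set, (H2) asserts that an explicit polynomial has no zero with $\eps>0$ and $\eta_1\cdots\eta_m\ne0$, which is a first order statement. Quantifying over all frames gives a formula for stability. Well-posedness requires one more quantifier, over $\omega$.
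\end{proof}

\section{Local limit theorems}\label{sec:LLT}

\begin{proof}[Proof of Theorem \ref{thm:LLT}]
The approximating sums are bounded in $L^1$, so the limit implies stability. Assume then that $\phi$ is stable, and take $\eps=1/n$. Choose finitely many $\chi\in C_c^\infty(\R^m)$ whose translates by $2\pi\Z^m$ sum to $1$, each having at most one zero $\zeta_0=(\tau_0,\xi_0)$ of $p(0,\cdot)$ in its support. If there is no such zero we set $\zeta_0=0$, and the attractors found below vanish. By \eqref{eq:Abel},
\[
\phi^{(n)}(x)=(2\pi)^{-m}(1+1/n)^{n+1}\sum_\chi nF(n,x).
\]
Also $e^{-i(n,x)\cdot\zeta_0}=\lambda^ne^{-ix\cdot\xi_0}$ with $\lambda=e^{-i\tau_0}$, and the zeros of $p(0,\cdot)$ correspond in this way to the points of $\Omega(\phi)$.

Fix $\chi$. By making the cones $\Sigma(A)$ disjoint, we partition $\R^m$ into sets $\Sigma\subseteq\Sigma(A)$, each defined by the signs of finitely many linear forms. It suffices to show that
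\[
f_n(x)=n\,e^{iX\cdot\zeta_0}1_\Sigma(X)F(X),\qquad X=(n,\lfloor x\rfloor),
\]
is a finite sum of terms $n^{-\tr E}H(n^{-E}(x-n\alpha))$, up to an error which tends to $0$ in $L^1(\R^d)$.\\

\noindent\textit{Step 1.} Let $W$ be the finite set of vectors which are essential, in the sense of Remark \ref{rmk:essential}, for one of the frames $(\zeta_\nu,A)$. Every non-zero $v\in W$ has positive entries. Indeed, $K_{(1,v)}\ne0$, so $\ord_{(1,v)}p=\ord_{(1,v)}g\ge1$. If $v_j$ were $0$, then $p(0,\cdot)$ would vanish on the $\eta_j$-axis and $\Omega(\phi)$ would be infinite.

Write the time coordinate as $X\cdot e_1=\sum_ja_jy_j$, and let $l$ be the first index with $a_l\ne0$. Since $e_1\in\mathcal V$, we have $|y_l|\asymp n$ when $X\in\Sigma$. The remaining coordinates of the point $(n,x)$ have the form $(y_j)_{j\ne l}=G(x-n\alpha)$, with $G\in\mathrm{Gl}_d(\R)$ and $\alpha\in\R^d$. They differ by $O(1)$ from those of $X$. Proposition \ref{prop:kernel} and \eqref{eq:coercive} give
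\[
|f_n(x)|\le C\sum_{v\in W}n^{-\kappa|v_l-1|}\prod_{j\ne l}\frac1{1+|y_j|}\exp\Big(-\kappa\Big|\log\frac{1+|y_j|}{n^{v_j}}\Big|\Big).
\]
Each product has bounded integral, so the terms with $v_l\ne1$ are negligible. For $v\in W$ with $v_l=1$ and for $M>1$, let $Q_v=\{x:M^{-1}\le n^{-v_j}|y_j|\le M\text{ for }j\ne l\}$. For large $n$ these sets are disjoint, and the integral of $|f_n|$ outside their union is at most $CM^{-\kappa}+o(1)$.\\

\noindent\textit{Step 2.} Fix such a $v$ and put $\mu=\sum_{j\ne l}v_j$. Regard $n^\mu f_n$ as a function of $Y_j=n^{-v_j}y_j$, $j\ne l$. We claim that it converges almost everywhere.

With these $Y_j$ fixed, $n^{-v}A^*X$ converges to a point $Y$, where $Y_l$ is determined by $\sum_{v_j=1}a_jY_j=1$. No non-zero linear form vanishes identically on this affine hyperplane. So for almost every choice, all coordinates of $Y$ are non-zero and each form defining $\Sigma$ has eventually constant sign at $X$. If eventually $X\notin\Sigma$, the limit is $0$. Otherwise $n^{v_j}h_j\to1/|Y_j|$, and \eqref{eq:tail} shows that, for every $R\geq1$,
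\[
n^\mu f_n=n^{\mu+1}\int\chi(1-\Xi)K(1/n,\zeta)e^{-iX\cdot(\zeta-\zeta_0)}\,d\zeta+O(R^{-1}).
\]
The integral extends over shrinking boxes of volume $O(R^mn^{-\mu-1})$ centered at the points $\zeta_\nu$. Near a center which is not a zero of $p(0,\cdot)$ in $\supp\chi$, we have $\chi K=O(1/n)$, and the contribution tends to $0$. Near $\zeta_0$, substitute $\zeta=\zeta_0+An^{-v}\eta$. The cutoff and the exponential converge, and $K\to K_{(1,v)}(1,\eta)$ boundedly almost everywhere. Thus the first term converges for each $R$. Hence $n^\mu f_n$ is a Cauchy sequence, which proves the claim.

The limit $H_v$ is integrable by Fatou's lemma. On $Q_v$ the functions $n^\mu f_n$ are bounded by $CM^d$, so the convergence there holds in $L^1$ of the rescaled variables. Letting $n\to\infty$ and then $M\to\infty$, we obtain the required approximation with $E=G^{-1}\diag(v_j)_{j\ne l}\,G$ and $H=H_v\circ G$.
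\end{proof}

\section{Examples}\label{sec:Examples}

We shall use the following test for (H2). Suppose that $|p|$ is comparable to a polynomial with non-negative coefficients in $\eps$ and the absolute values of finitely many affine functions of $\zeta$. In the lattice case it is enough to have this for small $\eps$, near each zero of $p(0,\cdot)$. If $0,w_1,\dots,w_m$ are distinct, the order in $t$ of an affine function at $\zeta_0+At^{w'}\eta$ is the same for all $\eta\in(\R\setminus\{0\})^m$. The same is then true of $p$. Since $p_w$ is non-zero at some such point, it is non-zero at all of them.

\subsection{Dissipative systems with several drifts}\label{subsec:drifts}

Let $(\lambda,\xi_0)\in\Omega(\phi)$. For $\xi$ near $0$, the matrix $\hat\phi(\xi_0+\xi)$ is analytically similar to $\lambda\Phi(\xi)\oplus\Phi'(\xi)$, where $1$ is the only eigenvalue of $\Phi(0)$ and $\lambda$ is not an eigenvalue of $\Phi'(0)$. We call $\Phi$ a \textit{reduced symbol}. For $N=1$, the next proposition contains the stability theorem of \cite{RSC}.

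\begin{proposition}\label{prop:drifts}
Suppose that $\hat\phi$ has spectral radius at most $1$, and that at each point of $\Omega(\phi)$ there is a reduced symbol of the form
\[
\Phi(\xi)=\diag(e^{i\alpha_1\cdot\xi},\dots,e^{i\alpha_k\cdot\xi})+O(R(\xi))
\]
with spectral radius at most $1-cR(\xi)$. Here $\alpha_j\in\R^d$, and $R=\sum_{i=1}^d\ell_i^{2k_i}$ for independent real linear forms $\ell_i$ and positive integers $k_i$. Then $\phi$ is stable.
\end{proposition}
\begin{proof}
Away from the zeros of $p(0,\cdot)$ there is nothing to check. We translate such a zero to the origin. The block $\Phi'$ contributes a non-vanishing factor to $p$ and a term $O(\eps)$ to $K$, so we may take $T=(1+\eps)I-e^{i\tau}\Phi(\xi)$. Put $\sigma_j=\tau+\alpha_j\cdot\xi$ and $a_j=\eps+|\sigma_j|+R(\xi)$.

By Gershgorin's theorem, the eigenvalues of $T$ can be numbered so that the $j$th is $1+\eps-e^{i\sigma_j}+O(R)$. Each has modulus at least $\eps+cR$. Hence $|\det T|\asymp\prod_ja_j$, which gives (H2). The $j$th row and column of $T$ are $O(a_j)$, so Cramer's rule gives $|K_{ij}|\le C\eps/\max(a_i,a_j)$. This gives (H1).

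Fix a frame at the origin and let $v\ne0$ be essential. Let $J$ be the set of $j$ for which $a_j=O(t)$ under the scaling $t^{(1,v)}$. Thus $j\in J$ means that $v_l\ge1$ whenever $\eta_l$ occurs in $\sigma_j$, and $v_l\ge1/(2k_i)$ whenever $\eta_l$ occurs in $\ell_i$. The entries of $K_{(1,v)}$ outside $J\times J$ vanish, so $J\ne\emptyset$. Since $\sigma_j,\ell_1,\dots,\ell_d$ are independent, all $v_l$ are then positive. Passing to the limit in $TK=\eps I$ shows that the $J\times J$ block of $K_{(1,v)}$ is $\eps T_*^{-1}$, where $T_*$ consists of the terms of weight $1$ in the $J\times J$ block of $T$.

Suppose that some $v_l$ is not among $1,1/(2k_1),\dots,1/(2k_d)$. The inequalities above survive a small decrease of $v_l$, so this block of $T$ still has order at least $1$ afterwards. Hence $\eta_l$ does not occur in $T_*$, and $v$ is not essential, a contradiction. There are therefore finitely many essential vectors, and (H3$'$) holds.
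\end{proof}

\noindent For instance, with $s$ as in \eqref{eq:example}, the proposition applies to
\[
\hat\phi(\xi)=(1-s)\begin{pmatrix}1&s\\0&e^{i\xi_1}\end{pmatrix}.
\]
At $\xi=(\eta_1/n,\eta_2/\sqrt n)$, the upper right entry of $\hat\phi^n$ converges to $\frac1{16}\eta_2^2e^{-\eta_2^2/16}(e^{i\eta_1}-1)/(i\eta_1)$. The corresponding attractor has $E=\diag(1,1/2)$ and fills the whole segment between the two drifts. So $\phi^{(n)}$ is not dominated by finitely many Gaussian packets.

\begin{corollary}
Suppose that $\hat\phi$ has spectral radius at most $1$, and that every reduced symbol $\Phi$ has spectral radius at most $1-c|\xi|^2$ near $0$. Then $\phi$ is stable if and only if, for every reduced symbol, $\Phi(0)=I$ and the matrices $\partial_1\Phi(0),\dots,\partial_d\Phi(0)$ are simultaneously diagonalizable.
\end{corollary}
\begin{proof}
If these matrices are diagonal and $\Phi(0)=I$, the bound on the spectral radius makes them purely imaginary. Proposition \ref{prop:drifts} then applies with $R=|\xi|^2$.

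For the converse we adapt an argument of Brenner \cite{Brenner}. Stability gives $\Phi(0)=I$. Write $\Phi(\xi)=I+iH(\xi)+O(|\xi|^2)$ with $H$ linear. The matrices $e^{iH(\xi)}=\lim_n\Phi(\xi/n)^n$ are uniformly bounded. So $H(\xi)$ is diagonalizable, with real eigenvalues and uniformly bounded spectral projections. For $w=(2,1,\dots,1)$, $p_w$ is a non-zero multiple of $\det(\tau I+H(\xi))$. Its zero set is a cone, which by Proposition \ref{prop:necessary} lies in finitely many hyperplanes through $0$. Hence there are distinct $\alpha_j\in\R^d$ such that, for almost every $\xi$, the eigenvalues of $H(\xi)$ are among the numbers $\alpha_j\cdot\xi$. The spectral projections are
\[
\prod_{i\ne j}\frac{H(\xi)-(\alpha_i\cdot\xi)I}{(\alpha_j-\alpha_i)\cdot\xi}.
\]
A bounded quotient of a polynomial by real linear forms is a polynomial, and hence a constant. So the projections do not depend on $\xi$.
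\end{proof}

\subsection{Degenerate parabolic systems}

Let $S_1,\dots,S_M$ be positive semidefinite Hermitian matrices, $\ell_1,\dots,\ell_M$ real linear forms and $k_1,\dots,k_M$ positive integers. We show that
\[
P(\xi)=\sum_j\ell_j(\xi)^{2k_j}S_j
\]
is stable, with no assumption of ellipticity or commutativity.

Condition (H1) holds because $P\ge0$. Also $|p|\asymp\det((\eps+|\tau|)I+P(\xi))$. By the Cauchy--Binet formula, this is a polynomial with non-negative coefficients in $\eps+|\tau|$ and the $\ell_j^{2k_j}$. So (H2) holds.

To check (H3), we note that $x\mapsto(I+\sum_jx_jS_j)^{-1}$ extends continuously to $[0,\infty]^M$. Indeed, suppose that $x_j\to\infty$ for $j\in J$ and that the other coordinates converge. Then $\sum_Jx_jS_j$ lies between $a\sum_JS_j$ and $b\sum_JS_j$ with $a,b\to\infty$, and the limit exists because inversion reverses the order of positive matrices. By the functional calculus, $K$ is a continuous function of the variables $\tau/\eps$ and $\eps^{-1/(2k_j)}\ell_j(\xi)$, each ranging over the compact set $\R\cup\{\infty\}$. Under any of our scalings, each of these variables tends either to an affine function of $\eta$, or to $\infty$ almost everywhere. So $K_w(\eps,\cdot)$ has a uniformly continuous version, and (H3) follows as in Proposition \ref{prop:necessary}.

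Positivity of $P$ alone is not enough. The system $\partial_tu=\nabla\operatorname{div}u$ has $P(\xi)=\xi\xi^*\ge0$. For $w=(0,0,-1,\dots,-1)$ we find $K_w=\eps(\eps-i\tau)^{-1}(I-\xi\xi^*/|\xi|^2)$, which violates (H3) when $d\ge2$.

\section{Appendix}

\subsection{Covering by thin cones}

\begin{lemma}\label{lem:cover}
Let $\ell$ be a non-zero linear form on an $n$-dimensional real vector space $V$. Call an ordered basis $v$, with coordinates $z_1,\dots,z_n$, admissible if $\ell$ is one of the $z_i$. Suppose that a number $c(v)>0$ is assigned to each admissible basis. Then there are finitely many admissible bases $v^\nu$ and functions $\psi_\nu$, with $\sum_\nu\psi_\nu=1$ off a finite union of linear hyperplanes, such that, in the coordinates of $v^\nu$:
\begin{enumerate}[a)]
\item $\psi_\nu$ vanishes outside the cone $\{|z_{i+1}|\le c(v^\nu)|z_i|\text{ for }1\le i<n\}$;
\item $\psi_\nu$ is smooth off the coordinate hyperplanes, and every $(z\partial)^\beta\psi_\nu$ is bounded there.
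\end{enumerate}
In particular, these closed cones cover $V$.
\end{lemma}
\begin{proof}
The case $n=1$ is trivial, and we argue by induction. Consider a line $\R v_1$. If $\ell(v_1)\ne0$, normalize $\ell(v_1)=1$, put $V'=\ker\ell$ and let $\ell'$ be any non-zero form on $V'$. If $\ell(v_1)=0$, let $V'$ be any complement of the line and put $\ell'=\ell|_{V'}$. In both cases $(v_1,v')$ is admissible whenever $v'$ is admissible for $\ell'$. Apply the inductive hypothesis to $V'$ with the constants $c(v_1,v')$. We extend the resulting functions $\psi'_\mu$ to $V$ by making them constant in the direction $v_1$.

For each of the finitely many bases $(v_1,v')$ so obtained, the inequality $|z_2|\le c(v_1,v')|z_1|$ holds on a neighborhood of $\R v_1$ in the projective space of $V$. Intersect these neighborhoods. By compactness, finitely many of the resulting open sets cover the projective space. Take a smooth partition of unity $\{\Psi\}$ subordinate to this cover. As functions on $V\setminus\{0\}$, all $(z\partial)^\beta\Psi$ are smooth and homogeneous of degree $0$, and hence bounded. The products $\Psi\psi'_\mu$ have the required properties.
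\end{proof}

\subsection{Algebraic sets in the coset ring}

\begin{lemma}\label{lem:coset}
Let $Y\subseteq\R^m$ be the zero set of a non-zero polynomial $q$. If $Y$ is a finite Boolean combination of cosets of arbitrary subgroups of $\R^m$, then $Y$ is a finite union of proper affine subspaces.
\end{lemma}
\begin{proof}
The set $Y$ is a finite union of sets $C\setminus(C_1\cup\dots\cup C_k)$, where $C$ is a coset of a subgroup $G$ and the $C_i\subseteq C$ are cosets of subgroups of $G$. After splitting $C$ into finitely many smaller cosets, we may assume that these subgroups have infinite index in $G$.

Let $a\in C$ and $n=1+\deg q$. By a lemma of B. H. Neumann \cite{Neumann}, a group is not a finite union of cosets of subgroups of infinite index. We can therefore choose $h_1,\dots,h_n\in G$ successively so that $a+\sum_{j\in S}h_j$ avoids $\bigcup_iC_i$ for every non-empty $S\subseteq\{1,\dots,n\}$. All these points lie in $Y$. Since $\sum_S(-1)^{|S|}q(a+\sum_{j\in S}h_j)=0$, where the sum includes the empty set, we obtain $q(a)=0$.

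Thus $q$ vanishes on $C$. Since $C$ contains a full lattice in its affine hull, $q$ vanishes on that hull. Hence $Y$ is the union of these hulls.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ARV} P. H. Alves, E. Randles and J. M. Valdovinos. Generalized Gaussian estimates and local limit theorems for discrete convolution powers of complex functions: the $d$-dimensional case. arXiv:2602.13437, 2026.
\bibitem{Bellotti} T. Bellotti. A Lax convergence theorem and $\ell^p$ stability for linear explicit vectorial schemes. arXiv:2612.26976, 2026.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy. \textit{Real Algebraic Geometry}. Springer, 1998.
\bibitem{Boman} J. Boman. Supremum norm estimates for partial derivatives of functions of several real variables. \textit{Illinois J. Math.} 16, 1972.
\bibitem{Brenner} P. Brenner. The Cauchy problem for systems in $L_p$ and $L_{p,\alpha}$. \textit{Ark. Mat.} 11, 1973.
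\bibitem{CCW} A. Carbery, M. Christ and J. Wright. Multidimensional van der Corput and sublevel set estimates. \textit{J. Amer. Math. Soc.} 12, 1999.
\bibitem{Cohen} P. J. Cohen. On a conjecture of Littlewood and idempotent measures. \textit{Amer. J. Math.} 82, 1960.
\bibitem{dLM} K. de Leeuw and H. Mirkil. A priori estimates for differential operators in $L_\infty$ norm. \textit{Illinois J. Math.} 8, 1964.
\bibitem{DSC} P. Diaconis and L. Saloff-Coste. Convolution powers of complex functions on $\Z$. \textit{Math. Nachr.} 287, 2014.
\bibitem{Fedoryuk} M. V. Fedoryuk. On the stability in $C$ of the Cauchy problem for difference and partial differential equations. \textit{USSR Comput. Math. Math. Phys.} 7, 1967.
\bibitem{GV} S. Gindikin and L. R. Volevich. \textit{The Method of Newton's Polyhedron in the Theory of Partial Differential Equations}. Kluwer, 1992.
\bibitem{Kreiss59} H.-O. Kreiss. \"Uber Matrizen die beschr\"ankte Halbgruppen erzeugen. \textit{Math. Scand.} 7, 1959.
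\bibitem{Kreiss62} H.-O. Kreiss. \"Uber die Stabilit\"atsdefinition f\"ur Differenzengleichungen die partielle Differentialgleichungen approximieren. \textit{BIT} 2, 1962.
\bibitem{Loj} S. \L ojasiewicz. \textit{Ensembles semi-analytiques}. IHES, 1965.
\bibitem{NRS} A. Nagel, F. Ricci and E. M. Stein. Singular integrals with flag kernels and analysis on quadratic CR manifolds. \textit{J. Funct. Anal.} 181, 2001.
\bibitem{Neumann} B. H. Neumann. Groups covered by permutable subsets. \textit{J. London Math. Soc.} 29, 1954.
\bibitem{RSC} E. Randles and L. Saloff-Coste. Convolution powers of complex functions on $\Z^d$. \textit{Rev. Mat. Iberoam.} 33, 2017. arXiv:1507.03501.
\bibitem{Schreiber} B. M. Schreiber. Measures with bounded convolution powers. \textit{Trans. Amer. Math. Soc.} 151, 1970.
\bibitem{Serdyukova} S. I. Serdyukova. A necessary and sufficient condition for stability in the uniform metric of systems of difference equations. \textit{Dokl. Akad. Nauk SSSR} 173, 1967.
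\bibitem{Tarski} A. Tarski. \textit{A Decision Method for Elementary Algebra and Geometry}. University of California Press, 1951.
\bibitem{Thomee} V. Thom\'ee. Stability of difference schemes in the maximum-norm. \textit{J. Differential Equations} 1, 1965.
\bibitem{Widlund} O. B. Widlund. Stability of parabolic difference schemes in the maximum norm. \textit{Numer. Math.} 8, 1966.
\end{thebibliography}

\end{document}
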